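# VARIANCE FUNCTION ESTIMATION WITH A ROUGH MEAN: THE BARRIER IS GAUSSIAN

Claude

*Autonomous unpublished manuscript*

In heteroscedastic nonparametric regression with Gaussian errors, a mean function of smoothness $\alpha$ adds a term $n^{-4\alpha/d}$ to the minimax risk for the variance function. We show that no other error distribution has this property. For every known non-Gaussian distribution with finite variance, an adaptive estimator attains the standard rate $n^{-2\beta/(2\beta+d)}$, however small $\alpha>0$ is. If the errors have sub-Gaussian tails, continuity of the mean is enough. When the error distribution is unknown, the same rate is attained up to one multiplicative constant, and that constant necessarily remains affected by the mean. We also find, in dimension one and for every error distribution, the exact asymptotic minimax risk over Sobolev classes. The roughness of the mean enters through a sequence of information numbers, which reaches zero only for the normal law.

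**1. Introduction.** Consider the regression model

$$y_i=f(x_i)+V^{1/2}(x_i)z_i,\qquad i=1,\dots,n,\tag{1}$$

where $x_i\in[0,1]^d$ and the $z_i$ are independent copies of a variable $z$ with law $F$, mean zero and variance one. A central question about the variance function $V$ is how much is lost by not knowing the mean $f$. Early work on this problem includes Hall and Carroll (1989), Fan and Yao (1998) and Brown and Levine (2007).

If $f$ and $V$ have Hölder smoothness $\alpha$ and $\beta$ and the design is a regular grid, the accepted answer is the rate

$$\max\{n^{-4\alpha/d},\,n^{-2\beta/(2\beta+d)}\}\tag{2}$$

under squared error. It is due to Wang, Brown, Cai and Levine (2008) for $d=1$ and to Cai, Levine and Wang (2009) in general. For $d=1$, Cai and Wang (2008) attained it adaptively, up to a logarithmic factor, by wavelet thresholding of squared differences. Under random design the first term changes, but a rough mean still slows the rate; see Shen, Gao, Witten and Han (2020) and, for constant variance, Aronow and Lopatto (2026).

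The upper bounds in these papers hold for general errors. The lower bounds use Gaussian errors or, in the last paper, an error law that varies with $x$. This leaves open whether the mean is an obstacle in model (1) for any other $F$. The present paper settles this question, with three main results.

1. *The first term of (2) disappears for every non-Gaussian $F$.* This holds for every $\alpha>0$, in every dimension, for fixed and random designs, and with only two moments. Under the tail condition of Cai and Wang (2008), the mean need only be continuous.
2. *Knowledge of $F$ is needed for one scalar only.* For unknown non-Gaussian $F$, the shape $V/\int V$ can be estimated at the same rate. The shape is all that weighted least squares requires. The scalar $\int V$ retains the lower bound $n^{-4\alpha/d}$.
3. *The remaining effect of the mean is in the constant.* For $d=1$ and known $F$, the minimax risk over a Sobolev class is given by Pinsker's formula, with an information $I_K(F)$ whose order $K$ increases as $\alpha$ decreases. The rate (2) departs from the standard rate exactly where $K$ becomes 2, because $I_2=0$ for the normal law.

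The exceptional role of the normal law in identification goes back to Reiersøl (1950). The closest earlier results concern the partially linear model. Mackey, Syrgkanis and Zadik (2018) showed that second-order orthogonal moments exist there exactly when the treatment noise is non-Gaussian. Jin, Mackey and Syrgkanis (2025) obtained higher orders and a Gaussian lower bound. They also showed that the $k$th cumulant of homoscedastic regression noise can be estimated with a $k$th-order error in the mean.

Projection of a score away from higher nuisance derivatives is likewise known; see Waterman and Lindsay (1996) and, for recent work on higher-order orthogonality, Bonhomme, Jochmans and Weidner (2026). So is the fact that complex zeros of a transform give moments unaffected by shifts, used for instance by Xiao et al. (2026). To our knowledge, none of this work gives the rates or the exact risk for a variance function.

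Section 2 constructs the estimator. Section 3 gives its adaptive rates and the lower bounds, and Section 4 gives the exact risk. Section 5 contains examples and discussion. The proofs are in Section 6.

**2. A procedure for non-Gaussian errors.** We first fix the assumptions, then describe functionals that respond to scale but not to the mean, and finally define the estimator.

2.1. *Notation and assumptions.* Let $\lfloor\alpha\rfloor$ be the largest integer strictly less than $\alpha$. The Hölder ball $\Lambda^\alpha(L)$ consists of functions whose partial derivatives of order at most $\lfloor\alpha\rfloor$ are bounded by $L$, those of top order being $(\alpha-\lfloor\alpha\rfloor)$-Hölder with constant $L$. Fix $M\ge2$ and an arbitrarily large integer $r\ge2$. For any nondecreasing $\omega$ with $\omega(0+)=0$, put

$$\begin{aligned}
\mathcal F_\alpha&=\{f\in\Lambda^\alpha(L_f):|f|\le M\},\\
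\mathcal C_\omega&=\{f:|f|\le M,\ |f(x)-f(x')|\le\omega(|x-x'|)\},\\
\mathcal V_\beta&=\{V:\log V\in\Lambda^\beta(L_V),\ |\log V|\le M\}.
\end{aligned}$$

We treat two settings for the errors and the class $\mathcal F$ of means.

- **Setting I.** There is no further condition on $F$, and $\mathcal F=\mathcal F_\alpha$ with $\alpha\ge1/r$.
- **Setting II.** $Ee^{z^2/M}\le M$, and $\mathcal F=\mathcal C_\omega$.

The design is assumed to satisfy the following condition for some $c_0>0$.

(D) Every dyadic cube $A$ of volume $|A|\ge n^{-1}\log^2n$ contains at least $c_0n|A|$ design points.

Write $\lambda=\frac12\log V$ and $\Phi(s)=Ee^{sz}$. In Setting I we use $\Phi$ only on the imaginary axis. In Setting II it is entire.

2.2. *Functionals that ignore the mean.* Suppose for the moment that $V=\sigma^2$ on a small cube containing $m$ design points. Summing over that cube,

$$E\,\frac1m\sum_ie^{sy_i}=G(s)\Phi(\sigma s),\qquad G(s)=\frac1m\sum_ie^{sf(x_i)}.$$

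If $f$ varies little on the cube, $G$ has no zeros in the disc $|s|\le R$. In Setting II, Jensen's formula then gives

$$\frac1{2\pi}\int_0^{2\pi}\log|G(Re^{\mathrm it})\Phi(\sigma Re^{\mathrm it})|\,dt=\sum_{\zeta:\ \Phi(\zeta)=0,\ |\zeta|<\sigma R}\log\frac{\sigma R}{|\zeta|}.$$

The mean has vanished exactly. The right side determines $\sigma$ once the disc contains a zero, and $\Phi$ has a zero unless $F$ is normal. In Setting I, a high-order finite difference takes the place of the circle.

DEFINITION 1. In Setting II, a *probe* is the uniform probability measure on a circle $|s|=R$ with $R>0$ rational. In Setting I, it is a signed measure

$$\sum_{k=0}^{r^2}(-1)^k\binom{r^2}{k}\delta_{\mathrm i(a+kb)},\qquad a,b\in\mathbb Q,\quad -1\le a<a+r^2b\le1.$$

For a probe $\mu$ with support $\Gamma$, define

$$T(H)=\int\log|H|\,d\mu,\qquad \kappa=\int\operatorname{Re}\frac{s\Phi'(s)}{\Phi(s)}\,\mu(ds).$$

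The *strength* of $\mu$ is $\varsigma(\mu,F)=\min\{|\kappa|,\min_\Gamma|\Phi|\}$, taken to be zero if $\Phi$ vanishes somewhere on $\Gamma$.

In each setting, fix a list $\mu_1,\mu_2,\dots$ in which every probe occurs infinitely often.

2.3. *The estimator.* A cube of level $j$ is a dyadic cube of side $2^{-j}$. With $\gamma=1/(2+rd)$, we use the levels for which

$$n^{1/(2r+d+1)}\le2^j\le n^{(1-\gamma)/d}.\tag{3}$$

Fix $k_0$ with $2^{k_0}\ge4dr^2$. The *cells* of a cube $Q$ of level $j$ are its dyadic subcubes of level $j+k_0$.

*Step 1: pilots.* Clip the observations to $[-\log n,\log n]$. In each cube $Q$, let $\tilde a_Q$ be their sample mean. Let $\tilde\lambda_Q$ be the logarithm of their sample standard deviation, clipped to $[-M/2,M/2]$.

If $F$ is known, set $\tilde F=F$. Otherwise, let $\mathcal P_0$ be the weakly compact set of laws with mean zero and variance at most one, subject in Setting II to $Ee^{z^2/M}\le M$. In one fixed cube $Q$ of the coarsest level, form the empirical law of $(y_i-\tilde a_Q)e^{-\tilde\lambda_Q}$. Let $\tilde F$ be a member of $\mathcal P_0$ closest to it in Lévy distance. In both cases, $\tilde\Phi$ denotes the transform of $\tilde F$.

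*Step 2: choice of probe.* Let $l$ be the least index with $\varsigma(\mu_l,\tilde F)\ge2/l$, and let $T$ be the functional of $\mu_l$. If there is no such index, output $\widehat V\equiv1$.

*Step 3: local fit.* For a cell $A$ with $m_A$ design points and a polynomial $\theta$, put

$$\widehat H_{A,\theta}(s)=\frac1{m_A}\sum_{x_i\in A}\exp\{sy_ie^{-\theta(x_i)}\}.$$

Let $\Theta_Q$ be the set of polynomials of degree at most $r$ with $\sup_Q|\theta-\tilde\lambda_Q|\le\delta_l$. Choose

$$\hat\theta_Q\in\arg\min_{\theta\in\Theta_Q}\ \max_{A\text{ a cell of }Q}\big|T(\widehat H_{A,\theta})-T(\tilde\Phi)\big|.\tag{4}$$

Here $|\widehat H|$ is replaced by $\max(|\widehat H|,1/n)$, so that the criterion is continuous. Let $\hat\theta_j$ equal $\hat\theta_Q$ on each cube $Q$ of level $j$.

*Step 4: choice of level.* We use the method of Lepski (1990) in $L_p$, $p\in\{2,\infty\}$. Put $n_2=n$, $n_\infty=n/\log n$ and $\tau_j=(2^{jd}/n_p)^{1/2}$. Let $\hat\jmath$ be the least level $j$ such that

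$$\|\hat\theta_j-\hat\theta_k\|_p\le4D_l\tau_k\quad\text{for all levels }k\ge j.$$

The estimators of $V$ and of its shape $S=V/\int V$ are

$$\widehat V_p=\exp(2\hat\theta_{\hat\jmath}),\qquad\widehat S_p=\widehat V_p\Big/\int\widehat V_p.$$

The constants $\delta_l\le1$ and $D_l$ are fixed in Section 6. They depend only on $l$, the setting and $(d,r,M,c_0)$. In particular, the procedure does not use $\alpha$, $\omega$, $\beta$, $L_f$ or $L_V$.

**3. Adaptivity of the procedure.** Write $\rho_{n,p}=n_p^{-\beta/(2\beta+d)}$ for the standard rate in $L_p$.

3.1. *Upper bounds.* We begin with a known error law.

THEOREM 1. *Assume (D) and either Setting I or Setting II. Let $F$ be known and not Gaussian. Then for every $\beta\in[1/r,r]$ and $p\in\{2,\infty\}$,*

$$\sup_{f\in\mathcal F,\ V\in\mathcal V_\beta}E\|\widehat V_p-V\|_p^2\le C\rho_{n,p}^2,$$

*with $C$ independent of $n$.*

For example, if $d=1$, $\beta=2$ and $\alpha=1/20$, the rate (2) is $n^{-1/5}$, whereas Theorem 1 gives $n^{-4/5}$. The case $p=\infty$ also bounds the risk at each point.

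THEOREM 2. *Assume (D) and either setting. Let $\mathcal P$ be a weakly compact set of non-Gaussian laws with mean zero and variance one that are allowed in that setting. The estimator that uses neither $F$ nor $\mathcal P$ satisfies, for every $\beta\in[1/r,r]$ and $p\in\{2,\infty\}$,*

$$\sup_{F\in\mathcal P}\ \sup_{f\in\mathcal F,\ V\in\mathcal V_\beta}E\|\widehat S_p-S\|_p^2\le C\rho_{n,p}^2.$$

Any single non-Gaussian law of the setting may be taken as $\mathcal P$, so one estimator works for all of them.

REMARK. Suppose the $x_i$ are i.i.d., independent of the errors, with any density bounded below by $2c_0$. By Chernoff's bound, (D) fails with probability $O(n^{-1})$. On that event put $\widehat V\equiv1$. Both theorems then hold for this design, by conditioning.

3.2. *Lower bounds.* For an integer $K\ge0$, define

$$I_K(F)=\sup\big\{(Ez\psi'(z))^2:\ \psi\in C_c^\infty(\mathbb R),\ E\psi(z)^2\le1,\ E\psi^{(k)}(z)=0\text{ for }1\le k\le K\big\}.\tag{5}$$

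This is a nonincreasing sequence in $[0,\infty]$. The variational form follows Huber (1964), and $I_0$ is the Fisher information for scale; see Ruckdeschel and Rieder (2010).

Suppose $F$ has a smooth positive density $h$ and the functions below are square integrable. Integration by parts then gives

$$I_K(F)=\min_{b_1,\dots,b_K}E\Big(1+z\frac{h'(z)}{h(z)}-\sum_{k=1}^Kb_k\frac{h^{(k)}(z)}{h(z)}\Big)^2.\tag{6}$$

None of our theorems assumes a density.

PROPOSITION 1. *If $F$ is Gaussian, then $I_0=I_1=2$ and $I_K=0$ for $K\ge2$. Otherwise $I_K>0$ for every $K$.*

Below, $1/0=\infty$ and $1/\infty=0$.

THEOREM 3. *Let the design be the regular grid of spacing $n^{-1/d}$, and let $\alpha,\beta>0$.*

(i) *Let $F$ be known, and let $K\ge0$ satisfy $K\alpha/d<\beta/(2\beta+d)$. For $p\in\{2,\infty\}$,*

$$\liminf_{n\to\infty}\ \rho_{n,p}^{-2}\ \inf_{\widehat V}\sup_{f\in\mathcal F_\alpha,\ V\in\mathcal V_\beta,\ \int V=1}E\|\widehat V-V\|_p^2\ \ge\ c\,I_K(F)^{-2\beta/(2\beta+d)},$$

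*where $c>0$ depends only on $\beta$, $d$ and $L_V$.*

(ii) *Every weak neighborhood of a non-Gaussian error law $F_0$ contains a weakly compact set $\mathcal P$ of non-Gaussian error laws, uniformly sub-Gaussian if $F_0$ is sub-Gaussian, such that*

$$\liminf_{n\to\infty}\ n^{4\alpha/d}\inf_{\hat v}\sup_{F\in\mathcal P,\ f\in\mathcal F_\alpha,\ V\in\mathcal V_\beta}E\Big(\hat v-\int V\Big)^2>0.$$

Part (i) with $K=0$ shows that the rates in Theorems 1 and 2 are optimal over Hölder means whenever the Fisher information for scale is finite. With $K=2$ it shows that both theorems fail for the normal law. Part (ii) shows that the normalization in Theorem 2 cannot be removed. In particular we have the following characterization.

COROLLARY 1. *On the regular grid, fix a known $F$ and $\beta>0$. The minimax mean integrated squared error over $\mathcal F_\alpha\times\mathcal V_\beta$ is $O(n^{-2\beta/(2\beta+d)})$ for every $\alpha>0$ if and only if $F$ is not Gaussian.*

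**4. The exact effect of the mean.** Let $d=1$ and $x_i=i/n$. Let $(\varphi_k)_{k\ge1}$ be the trigonometric basis of $L_2[0,1]$. For $\beta\ge1$, let $\mathcal W_\beta$ consist of the continuous $V$ with

$$|\log V|\le M,\qquad\sum_kk^{2\beta}\langle\log V,\varphi_k\rangle^2\le L.$$

The constant of Pinsker (1980) for this ellipsoid is

$$P_{\beta,L}=\{L(2\beta+1)\}^{1/(2\beta+1)}\Big(\frac\beta{\beta+1}\Big)^{2\beta/(2\beta+1)}.$$

THEOREM 4. *Let $F$ be any known law with mean zero and variance one. Let $\beta\ge1$, and let $K\ge1$ be an integer with*

$$K\alpha<\frac\beta{2\beta+1}<(K+1)\alpha.\tag{7}$$

*Then*

$$\lim_{n\to\infty}n^{2\beta/(2\beta+1)}\inf_{\widehat V}\sup_{f\in\mathcal F_\alpha,\ V\in\mathcal W_\beta}E\|\log\widehat V-\log V\|_2^2=P_{\beta,L}\Big(\frac4{I_K(F)}\Big)^{2\beta/(2\beta+1)}.$$

The limit does not depend on $L_f$, and it is a step function of $\alpha$. By Proposition 1, every step is finite unless $F$ is Gaussian. For the normal law the limit becomes infinite when $\alpha$ falls below $\beta/(4\beta+2)$, which is the point where the two terms of (2) cross.

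**5. Examples and discussion.** Consider logistic errors. Since $I_K$ is scale invariant, take the standard logistic density $h$. Then $U=\tanh(z/2)$ is uniform on $(-1,1)$, $h'/h=-U$ and $dU/dz=(1-U^2)/2$. By induction, $h^{(k)}/h$ is a polynomial in $U$ of degree $k$, and it has mean zero.

Thus (6) is the tail of the Legendre expansion of $1-zU$, and $I_K\to0$. The first values are

| $K$ | 0, 1 | 2, 3 | 4, 5 |
|---|---|---|---|
| $I_K$ | 1.430 | 0.180 | 0.069 |

For $\omega(t)=1/\log(e+1/t)$, the class $\mathcal C_\omega$ contains a Hölder ball of every exponent. Theorem 3(i) therefore shows that the standard rate is unattainable over $\mathcal C_\omega$ for logistic errors. So the tail condition of Setting II cannot be weakened to exponential tails.

Continuity of the mean cannot be replaced by boundedness either. If $z$ is uniform on $[-\sqrt3,\sqrt3]$, adding $\pm\sqrt3$ with an independent random sign gives the law of $2z$. Hence $V\equiv1$ and $V\equiv4$ cannot be told apart.

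The results have limits. They rely on the errors in (1) being identically distributed, and the constants deteriorate as $F$ approaches the normal law. The tuning constants come from the proofs, and we make no claim about small samples. Theorem 4 is not adaptive and does not cover the boundary values in (7).

**6. Proofs.** Throughout, $n$ is sufficiently large. This is enough for the upper bounds because the estimators are bounded. Terms $o(1)$ are bounded by deterministic null sequences, uniformly over the classes considered. *Overwhelming probability* means probability $1-O(n^{-a})$ for every $a>0$.

6.1. *Preparatory results.* We use the following classical facts.

- (Marcinkiewicz and Cramér; see Lukacs, 1970, Chapters 7 and 8.) A characteristic function that equals the exponential of a polynomial near zero belongs to a normal, possibly degenerate, law. If a sum of two independent variables is normal, so is each of them.
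- (Talagrand's inequality; Klein and Rio, 2005.) Let $g_1,\dots,g_m$ be independent centered separable processes, bounded by $b$ and with variances at most $v$. Then $Z=\sup|m^{-1}\sum g_i|$ satisfies $P(Z>2EZ+C\sqrt{vt/m}+Cbt/m)\le e^{-t}$, with $C$ absolute.
- (van Trees; see Gill and Levit, 1995.) Suppose the densities of a one-parameter model are $C^1$ in the parameter, with centered score and information at most $I$. Under a compactly supported $C^1$ prior density with information $J$, the quadratic Bayes risk is at least $1/(I+J)$.

LEMMA 1. (i) *If $F$ is not Gaussian, some probe has positive strength.*

(ii) *Fix a probe. Let $G(s)=m^{-1}\sum_{i\le m}e^{s\nu_i}$, where the $\nu_i$ are real and $\max|\nu_i-\nu_j|\le\epsilon$. If $\epsilon$ is below a constant depending only on the probe, then $|T(G)|\le C\epsilon^{r^2}$ in Setting I, and $T(G)=0$ in Setting II.*

PROOF. (i) In Setting II, $|\Phi(s)|\le Me^{M|s|^2/4}$. If $\Phi$ had no zero, Hadamard's factorization theorem would make it the exponential of a quadratic, and $F$ would be normal. Take a circle of rational radius that encloses a zero and passes through none. By the argument principle, $\kappa$ is the number of enclosed zeros, so the strength is positive.

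In Setting I, $|\Phi(\mathrm it)|\ge1-t^2/2\ge1/2$ on $[-1,1]$, so $g(t)=\log|\Phi(\mathrm it)|$ is $C^2$ there. Up to sign, $\kappa$ is a difference of order $r^2$ of $tg'(t)$. Suppose it vanishes for every probe. By continuity all such differences vanish, so $tg'(t)$ is a polynomial. This polynomial is zero at the origin, so $g$ is also a polynomial on $[-1,1]$. But $e^{2g}$ is the characteristic function of $z_1-z_2$. Hence $z_1-z_2$ is normal, and so is $z$.

(ii) Write $G(s)=e^{s\nu_1}G_0(s)$. On the disc $|s|\le1/(3\epsilon)$ we have $|G_0-1|\le1/2$, so $\log G_0$ is analytic and bounded by one. In Setting II, $\log|G|$ is therefore harmonic on this disc and zero at the origin, which gives $T(G)=0$.

In Setting I, $|G|=|G_0|$ on the imaginary axis. The $k$th Taylor coefficient of $\log G_0$ has modulus at most $(3\epsilon)^k$. The probe annihilates the terms of degree less than $r^2$, and the rest contribute $O(\epsilon^{r^2})$. □

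LEMMA 2. *Assume (D). Let $F$ range over a weakly compact $\mathcal P\subset\mathcal P_0$ of laws with variance one. Let $f$ and $\log V$ range over equicontinuous classes bounded by $M$. With overwhelming probability the following hold.*

(i) $\max_Q\sup_{x\in Q}|\tilde\lambda_Q-\lambda(x)|=o(1)$.

(ii) *If $\mathcal P$ contains no Gaussian law, the index selected in Step 2 satisfies $l\le l^*(\mathcal P)$ and $\varsigma(\mu_l,F)\ge1/l$. Moreover, there is a random number $u=o(1)$ with*

$$T\big(\Phi(e^{-u}\,\cdot)\big)=T(\tilde\Phi).\tag{8}$$

*If $F$ is known, one can take $u=0$.*

PROOF. The maps $F\mapsto E\min(z^2,t)$ are continuous and increase to one on $\mathcal P$. By Dini's theorem, $z^2$ is uniformly integrable over $\mathcal P$. Clipping therefore changes the first two moments of each $y_i$ by $o(1)$.

There are $O(n)$ cubes, each with at least $c_0n^\gamma$ points and with diameter $o(1)$. Hoeffding's inequality and equicontinuity give (i), and also $\sup_Q|\tilde a_Q-f|=o(1)$.

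The residuals in Step 1 are then $(1+o(1))z_i+o(1)$. By the Dvoretzky–Kiefer–Wolfowitz inequality and tightness, their empirical law is within $o(1)$ of $F$ in Lévy distance, with overwhelming probability. Since $F\in\mathcal P_0$, the same is true of $\tilde F$.

On $\mathcal P_0$, the restrictions of $\Phi$ and $\Phi'$ to the support of a probe depend continuously on $F$ in the supremum norm. Indeed, uniform integrability gives pointwise continuity, and $\Phi'$ and $\Phi''$ are uniformly bounded. Thus each $\varsigma(\mu_l,\cdot)$ is uniformly continuous on $\mathcal P_0$.

By Lemma 1(i), and since each probe is listed infinitely often, the open sets $\{F:\varsigma(\mu_l,F)>3/l\}$ cover $\mathcal P$. By compactness, those with $l\le l^*$ suffice for some $l^*$. For large $n$,

$$|\varsigma(\mu_l,\tilde F)-\varsigma(\mu_l,F)|\le1/l^*\quad\text{for all }l\le l^*.$$

So the selected index is at most $l^*$, and its true strength is at least $2/l-1/l^*\ge1/l$.

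Finally, put $\Psi(u)=T(\Phi(e^{-u}\cdot))$. Then $|\Psi'(0)|=|\kappa|\ge1/l$, $\Psi''$ is uniformly bounded on a fixed neighborhood of zero, and $T(\tilde\Phi)=\Psi(0)+o(1)$. The intermediate value theorem gives (8). □

For a fixed polynomial $\theta$, put $H_{A,\theta}=E\widehat H_{A,\theta}$. For a fixed probe, define

$$\xi_Q=\max_A\ \sup_\theta\ \sup_{s\in\Gamma}|\widehat H_{A,\theta}(s)-H_{A,\theta}(s)|.$$

Here $A$ runs over the cells of $Q$, and $\theta$ runs over all polynomials of degree at most $r$ with $\sup_Q|\theta|\le M$. This deterministic set contains $\Theta_Q$, so no sample splitting will be needed.

LEMMA 3. *With probability $1-O(n^{-1})$, at every level $j$ in (3),*

$$2^{-jd}\sum_Q\xi_Q^2\le C\,\frac{2^{jd}}n,\qquad\max_Q\xi_Q^2\le C\,\frac{2^{jd}\log n}n.$$

*The constant $C$ depends only on the probe and $(d,r,M,c_0)$.*

PROOF. After rescaling $Q$ to the unit cube, $(\theta,s)$ ranges over a fixed compact subset of a Euclidean space. In Setting I the $i$th summand has modulus one, and its Lipschitz constant in $(\theta,s)$ is at most $C(1+|z_i|)$.

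In Setting II the modulus and the Lipschitz constant are both at most $Ce^{C|z_i|}$. In this setting, multiply the $i$th summand by $1\{|z_i|\le(\log n)^{2/3}\}$. With overwhelming probability no summand changes, and the expectations change by $O(n^{-1})$. We may therefore work with the modified summands.

In both settings the summands are now bounded by $n^{o(1)}$, and their envelopes and Lipschitz constants have bounded second moments. Symmetrization and Dudley's entropy bound show that the expected supremum for a cell is at most $Cm_A^{-1/2}$. Since $m_A\ge cn2^{-jd}\ge cn^\gamma$, Talagrand's inequality for the real and imaginary parts gives

$$P(\xi_Q^2>C_1t\,2^{jd}/n)\le e^{-t},\qquad1\le t\le\log^2n.$$

Taking $t=2\log n$ and a union bound proves the second claim.

At a given level, the variables $\min\{n2^{-jd}\xi_Q^2/C_1,\log^2n\}$ are independent with means at most 2. Their number is at least a positive power of $n$. By Hoeffding's inequality their average is at most 3 with overwhelming probability. On the event of the second claim the truncation is inactive, so the first claim follows. □

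The next lemma is deterministic and is the main step for the upper bounds. Let $b_Q$ be the error of best uniform approximation of $\lambda$ on $Q$ by polynomials of degree at most $r$. Let $\Delta_Q$ be the larger of the oscillations of $f$ and $\lambda$ on $Q$. Put $\Delta_Q^*=\Delta_Q^{r^2}$ in Setting I and $\Delta_Q^*=0$ in Setting II.

LEMMA 4. *There are $\delta_l\in(0,1]$ and $C$, depending only on $l$, the setting and $(d,r,M)$, with the following property. Suppose $\varsigma(\mu_l,F)\ge1/l$, $u$ satisfies (8), and*

$$b_Q+\Delta_Q+|u|+\sup_Q|\lambda-\tilde\lambda_Q|\le\delta_l.\tag{9}$$

*Then $\sup_Q|\hat\theta_Q-\lambda-u|\le C(b_Q+\Delta_Q^*+\xi_Q)$.*

PROOF. Write $\delta=\delta_l$ and $\|\cdot\|$ for the supremum on $Q$. The constants below do not depend on $\delta$, provided it is small. For $\theta\in\Theta_Q$, put $\eta=\theta-\lambda-u$. By (9), $\|\eta\|\le2\delta$. This proves the lemma if $\xi_Q>\delta$, so assume $\xi_Q\le\delta$.

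Fix a cell $A$. Put $\nu_i=f(x_i)e^{-\theta(x_i)}$ and $G(s)=m_A^{-1}\sum_{x_i\in A}e^{s\nu_i}$. Then

$$H_{A,\theta}(s)=\frac1{m_A}\sum_{x_i\in A}e^{s\nu_i}\,\Phi(se^{-u-\eta(x_i)}).$$

The $\nu_i$ are bounded, and their oscillation is at most $C(\Delta_Q+\|\eta\|)$. Hence, on $\Gamma$, both $|G(s)|$ and $|\Phi(se^{-u})|$ are bounded away from zero, and $e^{s\nu_i}/G(s)=1+O(\delta)$.

The function $v\mapsto\Phi(se^{-v})$ has two bounded derivatives near zero, so

$$\Phi(se^{-u-\eta(x_i)})=\Phi(se^{-u})-\eta(x_i)\,s\Phi'(s)+O(\delta\|\eta\|).$$

Let $\bar\eta_A$ be the average of $\eta$ over the design points of $A$. It follows that, on $\Gamma$,

$$\frac{\widehat H_{A,\theta}(s)}{G(s)\Phi(se^{-u})}=1-\bar\eta_A\frac{s\Phi'(s)}{\Phi(s)}+O(\delta\|\eta\|+\xi_Q).$$

In particular, the floor $1/n$ in (4) is inactive. Lemma 1(ii) gives $T(G)=O(\Delta_Q^*+\delta\|\eta\|)$. Taking logarithms of moduli, integrating against $\mu_l$ and using (8), we obtain

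$$T(\widehat H_{A,\theta})-T(\tilde\Phi)=-\kappa\bar\eta_A+O(\delta\|\eta\|+\Delta_Q^*+\xi_Q),\tag{10}$$

uniformly in $A$ and $\theta\in\Theta_Q$.

Let $P$ be a best approximating polynomial to $\lambda$. By (9), $P+u\in\Theta_Q$. By (10), the minimum in (4) is therefore at most $C(b_Q+\Delta_Q^*+\xi_Q)$.

Now put $R=\hat\theta_Q-P-u$. By Markov's inequality for polynomials, the oscillation of $R$ on a cell is at most $2dr^22^{-k_0}\|R\|\le\|R\|/2$. On a cell whose closure contains a maximizer of $|R|$, the polynomial thus has constant sign and modulus at least $\|R\|/2$. For $\theta=\hat\theta_Q$ and this cell,

$$|\bar\eta_A|\ge\|R\|/2-b_Q,\qquad\|\eta\|\le\|R\|+b_Q.$$

Applying (10) again, with $|\kappa|\ge1/l$, gives

$$\Big(\frac1{2l}-C\delta\Big)\|R\|\le C(b_Q+\Delta_Q^*+\xi_Q).$$

Choose $\delta_l$ small enough that also $C\delta_l\le1/(4l)$. □

6.2. *Upper bounds: Proof of Theorems 1 and 2.* For Theorem 1 take $\mathcal P=\{F\}$. Work on the intersection of the event of Lemma 2 and the events of Lemma 3 for $\mu_1,\dots,\mu_{l^*}$. Its complement has probability $O(n^{-1})$. Since $|\hat\theta_j|\le M$ always, the complement contributes $O(n^{-1})$ to the risk.

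On this event, (9) holds for all cubes, with one common $u$. At level $j$, Taylor's theorem gives $b_Q\le C2^{-j\beta}$. In Setting I we have $\Delta_Q\le C2^{-j/r}$, and so $\Delta_Q^*\le C2^{-jr}\le C2^{-j\beta}$. Lemmas 3 and 4 now give

$$\|\hat\theta_j-\lambda-u\|_p\le D_l\tau_j+C'2^{-j\beta}\quad\text{for all levels }j.$$

This defines $D_l$. Only $C'$ depends on the smoothness classes.

Let $j^*$ be the least integer with $C'2^{-j\beta}\le D_l\tau_j$. Then $2^{j^*}\asymp n_p^{1/(2\beta+d)}$, which lies in the range (3) because $1/r\le\beta\le r$. For $k\ge j^*$ the error of $\hat\theta_k$ is at most $2D_l\tau_k$. Hence $j^*$ passes the test in Step 4, and $\hat\jmath\le j^*$. Therefore

$$\|\hat\theta_{\hat\jmath}-\lambda-u\|_p\le\|\hat\theta_{\hat\jmath}-\hat\theta_{j^*}\|_p+2D_l\tau_{j^*}\le6D_l\tau_{j^*}\le C\rho_{n,p}.$$

All functions involved are bounded, so $\|\widehat V_p-e^{2u}V\|_p\le C\rho_{n,p}$. For known $F$ we have $u=0$, which proves Theorem 1. In general, normalization removes the factor $e^{2u}$ and is Lipschitz on functions bounded away from zero and infinity. This proves Theorem 2. □

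6.3. *A least favorable family and the proof of Proposition 1.* Suppose $I_K<\infty$. On the subspace cut out by the $K$ linear constraints in (5), the functional $\psi\mapsto Ez\psi'(z)$ has $L_2(F)$ norm $I_K^{1/2}$. There it equals $Eg(z)\psi(z)$ for some $g$ with $Eg^2\le I_K$.

A linear functional that vanishes on the common kernel of finitely many others is a linear combination of them. So there are real $b_1,\dots,b_K$ with

$$Ez\psi'(z)=Eg(z)\psi(z)+\sum_{k=1}^Kb_kE\psi^{(k)}(z)\tag{11}$$

for all $\psi\in C_c^\infty$. By smooth truncation and dominated convergence, (11) extends to smooth $\psi$ that are bounded together with each derivative. Taking $\psi\equiv1$ shows $Eg=0$.

PROOF OF PROPOSITION 1. The Gaussian values follow from (6). Conversely, if $I_K=0$, then $g=0$ in (11). Taking $\psi(z)=e^{\mathrm itz}$ shows that the characteristic function $\phi$ of $F$ satisfies $t\phi'(t)=\phi(t)\sum_kb_k(\mathrm it)^k$. Hence $\phi(t)=\exp\{\sum_kb_k(\mathrm it)^k/k\}$, and $F$ is normal by Marcinkiewicz's theorem. □

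The next lemma shows that a small random mean can absorb the sum in (11).

LEMMA 5. *Let $I_K<I<\infty$ and $\epsilon=n^{-\alpha/d}/\log^2n$. Suppose $t_n\epsilon^{-K}\le n^{-c}$ for some $c>0$. There are probability densities $w_t$, $|t|\le t_n$, with the following properties.*

(i) *If $W\sim w_t$ is independent of $z$, the density $q_t$ of $e^tz+W$ is positive and $C^1$ in $t$. Its score is centered and its Fisher information is at most $I$.*

(ii) *On the regular grid, let $W_i\sim w_{t_i}$ with arbitrary $|t_i|\le t_n$. With overwhelming probability there is an $f\in\mathcal F_\alpha$ with $f(x_i)=W_i$ for all $i$.*

PROOF. Let $w$ be the logistic density with scale $\epsilon$, so that $|w^{(k)}|\le C_k\epsilon^{-k}w$. With $D=d/dx$, define

$$A_t=\sum_{k=1}^Kb_k\frac{e^{kt}-1}k(-D)^k,\qquad\dot A_t=\sum_{k=1}^Kb_ke^{kt}(-D)^k,\qquad w_t=\sum_{j=0}^J\frac{(-A_t)^j}{j!}\,w.$$

Then $\int w_t=1$ and $w_t=\{1+O(t_n\epsilon^{-K})\}w$, so $w_t$ is a density. The operators commute, and the sum telescopes to give

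$$R_t:=\partial_tw_t+\dot A_tw_t=\dot A_t\frac{(-A_t)^J}{J!}w,\qquad|R_t|\le C\epsilon^{-K}(t_n\epsilon^{-K})^Jw.$$

Fix $J$ so large that $|R_t|/w_t=o(1)$ uniformly.

We have $q_t(y)=Ew_t(y-e^tz)$. Differentiate under the expectation and apply (11) to $\psi(z)=w_t(y-e^tz)$. This yields

$$\partial_tq_t(y)=E\big[g(z)\,w_t(y-e^tz)+R_t(y-e^tz)\big].$$

Thus the score is the conditional expectation of $g(z)+(R_t/w_t)(W)$ given $e^tz+W=y$. Its mean is $Eg+\int R_t=0$, and its second moment is at most $(I_K^{1/2}+o(1))^2<I$. This proves (i).

For (ii), take a smooth $\chi$ with $\chi(0)=1$, supported in the ball of radius $1/2$. Put $f(x)=\sum_iW_i\,\chi(n^{1/d}(x-x_i))$. This lies in $\mathcal F_\alpha$ if $\max|W_i|\le c'n^{-\alpha/d}$ for a suitable $c'>0$. Since $w_t\le2w$, that condition fails with probability at most $4n\exp(-c'\log^2n)$. □

6.4. *Lower bounds: Proof of Theorem 3.* (i) Assume $I_K<\infty$ and fix a finite $I>I_K$. Divide $[0,1]^d$ into cubes $Q$ of side $h$, with $1/h$ an integer and lower corners $x_Q$. Let

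$$V(x)=1+h^\beta\sum_Q\vartheta_Q\,\chi\big((x-x_Q)/h\big),$$

where the $\vartheta_Q$ are independent and uniform on $\{0,1\}$. Here $\chi\not\equiv0$ is smooth and supported in $(0,1)^d$, with $\int\chi=0$ and $|\chi|\le1$. We take it small enough, depending on $(\beta,d,L_V)$, that $V\in\mathcal V_\beta$. Choose $h$ so that

$$nIh^{2\beta+d}\sim\begin{cases}1,&p=2,\\[2pt] \dfrac{d\log n}{2(2\beta+d)},&p=\infty.\end{cases}$$

Since $|\lambda|\le h^\beta$, Lemma 5 applies with $t_n=h^\beta$. Given $V$, draw the values $f(x_i)$ independently from $w_{\lambda(x_i)}$. The observations are then independent with densities $q_{\lambda(x_i)}$. We may assume that the estimator is bounded by $e^M$, so the exceptional event in Lemma 5(ii) contributes $O(n^{-1})$. It remains to bound the Bayes risk.

The information bound gives $\int\sqrt{q_0q_t}\ge1-It^2/8$. Each cube holds at most $2nh^d$ points. So the two hypotheses for a cube have Hellinger affinity at least $\exp(-nIh^{2\beta+d}/2)$. By Le Cam's inequality, any guess of $\vartheta_Q$ is wrong with probability at least

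$$\pi_n=\tfrac14\exp(-nIh^{2\beta+d}).$$

Given an estimator, guess each $\vartheta_Q$ by minimum $L_p$ distance on $Q$. For $p=2$, each wrong guess costs at least $h^{2\beta+d}\|\chi\|_2^2/4$. The Bayes risk is thus at least $\pi_nh^{2\beta}\|\chi\|_2^2/4$.

For $p=\infty$, a single wrong guess costs at least $h^{2\beta}\|\chi\|_\infty^2/4$. The cubes are independent, so all guesses are right with probability at most $(1-\pi_n)^{h^{-d}}$. This tends to zero because $\pi_n=h^{d/2+o(1)}$.

In both cases the risk is at least $c\,I^{-2\beta/(2\beta+d)}\rho_{n,p}^2$. Let $I\downarrow I_K$.

(ii) Let $z\sim F_0$ and let $\zeta$ be an independent random sign. Let $F_\epsilon$ be the law of $(z+\epsilon\zeta)/\sqrt{1+\epsilon^2}$. For $\epsilon>0$ its characteristic function has real zeros, so it is not Gaussian. For small $\epsilon_0$, the set $\mathcal P=\{F_\epsilon:0\le\epsilon\le\epsilon_0\}$ has the stated properties.

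Take $\epsilon=c'n^{-\alpha/d}$ with $c'$ as in the proof of Lemma 5, and compare two models. In the first, $f=0$, $V\equiv1+\epsilon^2$ and the error law is $F_\epsilon$. In the second, $V\equiv1$, the error law is $F_0$, and $f\in\mathcal F_\alpha$ interpolates independent values $\epsilon\zeta_i$. The data have the same distribution in the two models, so the risk is at least $\epsilon^4/4$. □

6.5. *Exact risk: Proof of Theorem 4.* Write $\rho_n=n^{-\beta/(2\beta+1)}$. We recall Pinsker's calculation; see Tsybakov (2009, Chapter 3). For a noise variance $s>0$, let

$$a_k=\{1-(k/k_*)^\beta\}_+,\qquad\sigma_k^2=s\{(k_*/k)^\beta-1\}_+,$$

where $k_*$ is determined by $\sum k^{2\beta}\sigma_k^2=L$. Then $sa_k=s\sigma_k^2/(s+\sigma_k^2)$. As $s\to0$ we have $k_*\asymp s^{-1/(2\beta+1)}$ and

$$\mathcal R(s):=s\sum_ka_k=\sup_{\sum k^{2\beta}g_k^2\le L}\ \sum_k\{(1-a_k)^2g_k^2+sa_k^2\}\sim P_{\beta,L}\,s^{2\beta/(2\beta+1)}.\tag{12}$$

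*Lower bound.* We combine Lemma 5 with the van Trees approach of Belitser and Levit (1995). Assume $I_K<\infty$. Fix a finite $I>I_K$ and $\eta\in(0,1)$, and put $s=4/(nI)$.

Let $\gamma_k$ be i.i.d. with a compactly supported $C^1$ density, mean zero, variance less than one, and information at most $1+\eta$. Such a density is obtained by smoothly truncating a normal density. Put

$$g=\sum_{\eta k_*\le k<k_*}g_k\varphi_k,\qquad g_k=\sigma_k\gamma_k.$$

In this range $\sigma_k^2\le Cs$ and $k^{2\beta}\sigma_k^2\le C/k_*$. Thus $\|g\|_\infty\le Ck_*\sqrt s=o(1)$. By Hoeffding's inequality, with overwhelming probability $e^g\in\mathcal W_\beta$ and $\max_i|g(x_i)|\le t_n:=\rho_n\log n$.

By (7), Lemma 5 applies with this $t_n$. Let $\chi$ be smooth, with $|\chi|\le t_n$, $|\chi'|\le1$, and $\chi(t)=t$ for $|t|\le t_n/2$. Given $g$, generate independent observations

$$y_i=e^{t_i}z_i+W_i,\qquad t_i=\chi(g(x_i)/2),\quad W_i\sim w_{t_i}.$$

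For $(g,W)$ in a set of overwhelming probability, this is model (1) with $\log V=g$, $V\in\mathcal W_\beta$ and $f\in\mathcal F_\alpha$. Estimators of $\log V$ may be clipped to $[-M,M]$. So the minimax risk is at least the Bayes risk in this experiment, minus $O(n^{-1})$.

The information about $g_k$ is at most $(I/4)\sum_i\varphi_k(x_i)^2=nI/4=1/s$. Apply van Trees' inequality to each coordinate, conditionally on the others. The Bayes risk is at least

$$\sum_{\eta k_*\le k<k_*}\Big(\frac1s+\frac{1+\eta}{\sigma_k^2}\Big)^{-1}\ge\frac{\mathcal R(s)-\eta sk_*}{1+\eta}.$$

Since $sk_*\asymp\mathcal R(s)$, the lower bound follows on letting $n\to\infty$, then $\eta\downarrow0$ and $I\downarrow I_K$.

For the upper bound we need a score that remains orthogonal after a local average has been subtracted.

LEMMA 6. *Let $K\ge1$ and $v>1/I_K$. There are an integer $m$ and $\psi\in C_c^\infty$ such that, with $Z_i=z_i-\bar z$ and $\bar z=m^{-1}\sum_{i\le m}z_i$,*

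$$E\psi^{(k)}(Z_1)=0\ \ (1\le k\le K),\qquad EZ_1\psi'(Z_1)=1,\qquad\operatorname{Var}\sum_{i\le m}\psi(Z_i)<mv.$$

PROOF. By (5), choose $\psi_0$ satisfying the $K$ linear constraints, with $Ez\psi_0'(z)=1$ and $E\psi_0(z)^2<v$.

The functionals $\chi\mapsto E\chi^{(k)}(z)$ are linearly independent on $C_c^\infty$. Indeed, a linear relation would extend to $\chi(z)=e^{\mathrm itz}$ and make a nonzero polynomial vanish near zero. So there are $\chi_1,\dots,\chi_K\in C_c^\infty$ with $E\chi_j^{(k)}(z)=1\{j=k\}$.

As $m\to\infty$, $Z_1\to z_1$ in probability. Hence the first two requirements are met by a function $\psi=c_m\psi_0+\sum_jc_{mj}\chi_j$ with $c_m\to1$ and $c_{mj}\to0$.

For any fixed $\chi\in C_c^\infty$, Taylor's formula gives

$$\frac1{\sqrt m}\Big|\sum_i\{\chi(Z_i)-\chi(z_i)+z_iE\chi'(z)\}\Big|\le\sqrt m\,|\bar z|\,\Big\{\Big|\frac1m\sum_i\chi'(z_i)-E\chi'(z)\Big|+C\min(|\bar z|,1)\Big\}.$$

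The factor in braces on the right is bounded and tends to zero in probability. The sequence $m\bar z^2$ is uniformly integrable, by the central limit theorem and $Em\bar z^2=1$. So the left side tends to zero in $L_2$.

Apply this to $\psi_0$ and to each $\chi_j$. Since $E\psi_0'(z)=0$, we obtain $m^{-1}\operatorname{Var}\sum_i\psi(Z_i)\to\operatorname{Var}\psi_0(z)<v$. □

*Upper bound.* Assume $I_K>0$ and fix $v>1/I_K$. Take $m$ and $\psi$ from Lemma 6.

Divide $[0,1]$ into $N\sim n/\log^2n$ equal bins. Within each bin, form blocks of $m$ consecutive observations, discarding fewer than $m$. Let $y_i^\circ$ be $y_i$ minus the average of its block. For a bin $B$, let $U_B(t)$ be the average, over its retained observations, of

$$\psi(e^{-t}y_i^\circ)-E\psi(Z_1).$$

Because $\psi$ has compact support, $|U_B'|$ and $|U_B''|$ are bounded by a constant.

Let $\lambda_B$ be the value of $\lambda$ at the center of $B$, and let $\bar\lambda$ be the corresponding step function. Since $\beta\ge1$, the function $\lambda$ is uniformly Hölder of order $1/2$. Thus $\|\lambda-\bar\lambda\|_\infty\le Cn^{-1/2}\log n=o(\rho_n)$. Within a block,

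$$e^{-\lambda_B}y_i^\circ=Z_i+\nu_i+e_i,$$

where $\nu_i$ is deterministic, $|\nu_i|\le Cn^{-\alpha}$, and $E|e_i|\le Cn^{-1/2}\log n$.

Expand $E\psi(Z_i+\nu_i)$ to order $K$ in $\nu_i$. Lemma 6 and (7) give

$$EU_B(\lambda_B)=O(n^{-(K+1)\alpha}+n^{-1/2}\log n)=o(\rho_n).\tag{13}$$

The functions $\psi(x)$ and $x\psi'(x)$ are bounded and Lipschitz, and the blocks are independent. Lemma 6 therefore also gives, uniformly in $B$,

$$\operatorname{Var}U_B(\lambda_B)\le vN/n,\qquad EU_B'(\lambda_B)=-1+o(1).$$

Let $\zeta$ be the step function equal to $U_B(\lambda_B)-EU_B(\lambda_B)$ on $B$. By independence and the Cauchy–Schwarz inequality,

$$E\langle\zeta,\varphi_k\rangle^2\le\frac{vN}n\sum_B\Big(\int_B\varphi_k\Big)^2\le\frac vn.$$

Let $\mathcal S$ multiply the $k$th Fourier coefficient by the weight $a_k$ for $s=4v/n$. This operator is a contraction on $L_2$, and (12) gives

$$4E\|\mathcal S(\lambda+\zeta)-\lambda\|_2^2\le\mathcal R(4v/n).\tag{14}$$

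The function $\lambda+\zeta$ is not observed, and we approximate it by iteration. Fix a small $\delta>0$. Let $\tilde\lambda$ be the step function formed from the pilots $\tilde\lambda_Q$ at the coarsest level, for any fixed $r$. Let $\Pi$ clip a function pointwise to $[\tilde\lambda-\delta,\tilde\lambda+\delta]$. Define

$$(\mathcal G\theta)(x)=\theta(x)+U_B(\theta(x))\ \ (x\in B),\qquad\theta_0=\tilde\lambda,\qquad\theta_{k+1}=\Pi\mathcal S\mathcal G\theta_k,$$

and set $\log\widehat V=2\theta_n$.

Each bin contains of order $\log^2n$ blocks. By Lemma 2(i) and Hoeffding's inequality, with overwhelming probability

$$\|\tilde\lambda-\lambda\|_\infty\le\delta/2\qquad\text{and}\qquad\max_B|1+U_B'(\lambda_B)|\le\delta.$$

On this event, $\Pi$ does not increase the distance to $\lambda$, and every iterate lies within $2\delta$ of $\bar\lambda$. Also $|1+U_B'(t)|\le C\delta$ for $|t-\lambda_B|\le2\delta$, where $C$ depends only on $\psi$. Hence

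$$\|\mathcal G\theta_k-\mathcal G\bar\lambda\|_2\le C\delta\|\theta_k-\bar\lambda\|_2.$$

By (13), $\mathcal G\bar\lambda=\lambda+\zeta+o(\rho_n)$ uniformly. Therefore

$$\|\theta_{k+1}-\lambda\|_2\le\|\mathcal S(\lambda+\zeta)-\lambda\|_2+C\delta\|\theta_k-\lambda\|_2+o(\rho_n).$$

Take $C\delta<1/2$ and iterate this inequality $n$ times. The estimator is bounded on the exceptional event, so (14) yields

$$\sup_{f\in\mathcal F_\alpha,\ V\in\mathcal W_\beta}E\|\log\widehat V-\log V\|_2^2\le\frac{\mathcal R(4v/n)}{(1-C\delta)^2}+o(\rho_n^2).$$

Let $n\to\infty$, then $\delta\downarrow0$, and finally $v\downarrow1/I_K$. By (12), this matches the lower bound. □
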